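\documentclass[10pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ue}{U}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\rk}{rk}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cO}{\mathcal O}\newcommand{\hot}{\mathbin{\widehat\otimes}}
\begin{document}
\title{On quotient fields of enveloping algebras and W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $e$ be a nilpotent element of a simple Lie algebra $\g$ over an algebraically closed field of characteristic 0. A.~Petukhov proved that if $e$ is minimal, then $\Ue(\g)$ has the same quotient field as the tensor product of the W-algebra $\Ue(\g,e)$ with a Weyl algebra. We find all $e$ with this property. They form the closure of one orbit, which we list for every type. For the remaining $e$ the two quotient fields stay different after adjoining any number of Weyl generators to both.
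\end{abstract}
\maketitle

\section{Introduction}

Every noetherian domain has a quotient skew field, so such algebras can be compared birationally. The Gelfand--Kirillov conjecture compares $\Ue(\g)$ with a Weyl algebra over its centre. It holds in type $A$ \cite{GK}, and so does its version for W-algebras \cite{FMO}. A.~Premet \cite{Pr3} disproved it for simple Lie algebras not of type $A$, $C$ or $G_2$, and B.~Gavrish \cite{Ga} has recently disproved it in all types except $A$.

One can also compare $\Ue(\g)$ with the tensor product of a Weyl algebra and a W-algebra $\Ue(\g,e)$. By a theorem of I.~Losev \cite{Lo1}, the two always agree after a completion. For $e$ in the minimal orbit, Premet \cite{Pr2} related them up to an involution and A.~Petukhov \cite{Pe} proved that their quotient fields are isomorphic. G.~Liu \cite{Li} refined this to an isomorphism of localizations. In type $A$ all orbits are essentially covered by \cite{FMO}; see also the inverse Hamiltonian reductions of \cite{BN}. For regular $e$ the question is the Gelfand--Kirillov conjecture itself.

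In this paper we answer the question for every simple $\g$ and every $e$ (Theorem~\ref{T}). Petukhov's theorem extends to no further nonzero orbit in types $C_n$, $F_4$, $G_2$. In the other types it extends exactly to the closure of the orbit shown in Table~1.

Several of our tools come from earlier work. We deform the grading attached to $e$ until a larger orbit appears, as is done for Whittaker pairs in \cite{GGS}; compare also \cite{BG}. Leading terms of locally nilpotent derivations are played against anisotropy in \cite{Ga}, where a conic excludes a full set of Weyl generators. We need the exact number of Weyl-type coordinates, and we find it using Galois cohomology. Torsors under the centralizer of a regular element were applied to rationality questions in \cite{CKPR}.

Throughout, $\F$ is an algebraically closed field of characteristic 0, and all fields contain $\F$.

\section{W-algebras}\label{SW}

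Let $\g\cong\g^*$ be a simple Lie algebra over $\F$ with adjoint group $G$ and quotient map $\pi:\g\to\g/\!/G$. Let $Z$ be the centre of $\Ue(\g)$ and $K$ its quotient field. For an $\mathfrak{sl}_2$-triple $\{e,h,f\}$ put
$$d(e):=\tfrac12\dim Ge,\qquad S_e:=e+\g^f,\qquad \kappa(t):=t^2\Ad(t^{-h}).$$
The action $\kappa$ contracts $S_e$ to $e$. The W-algebra $\Ue(\g,e)$ is a filtered algebra with associated graded algebra $\F[S_e]$, and it is free over $Z$. The fibres of $\pi|_{S_e}$ are reduced and irreducible \cite{Pr1}. The regular semisimple fibres are smooth and symplectic, and the nilpotent fibre is a conical symplectic singularity. We have $\Ue(\g,0)=\Ue(\g)$.

For the labels, dimensions and closure order of nilpotent orbits we refer to \cite{CM, Sp}. Define an orbit $\mathbb O_\g$ as follows (we use $\mathfrak{sp}_{2n}$ for $n\ge2$ and $\mathfrak{so}_N$ for $N\ge7$).
$$\mbox{Table 1}$$
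$$\begin{array}{|c|c|c|c|c|c|c|}\hline
\g&\mathfrak{sl}_n&\mathfrak{sp}_{2n}&\mathfrak{so}_{4m}&\mathfrak{so}_{4m+1}&\mathfrak{so}_{4m+2}&\mathfrak{so}_{4m+3}\\\hline
\mathbb O_\g&(n)&(2,1^{2n-2})&(3,2^{2m-2},1)&(2^{2m},1)&(5,2^{2m-2},1)&(3,2^{2m})\\\hline\end{array}$$
$$\begin{array}{|c|c|c|c|c|c|}\hline
\g&G_2&F_4&E_6&E_7&E_8\\\hline
\mathbb O_\g&A_1&A_1&2A_2+A_1&4A_1&4A_1\\\hline\end{array}$$
A nilpotent $e\in\mathfrak{so}_N$ lies in $\overline{\mathbb O}_\g$ if and only if $\rk e^2\le1,0,3,1$ for $N\equiv0,1,2,3\pmod4$ respectively.

\subsection{Quotient fields and the main result}
As in \cite{Pe}, $W_d$ is the $d$-th Weyl algebra, and $A\approx B$ means that $A$ and $B$ have isomorphic quotient fields.

\begin{theorem}\label{T}
For a nilpotent element $e\in\g$ the following are equivalent:

a) $\Ue(\g)\approx\Ue(\g,e)\otimes W_{d(e)}$ by an isomorphism which is the identity on $Z$;

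b) $\Ue(\g)\otimes W_a\approx\Ue(\g,e)\otimes W_{d(e)+a}$ for some $a\ge0$;

c) $e$ lies in the closure of $\mathbb O_\g$.
\end{theorem}

Denote by $D_a(e)$ the quotient field of $\Ue(\g,e)\otimes W_{d(e)+a}$, and write $e\sim e'$ if $D_0(e)\cong D_0(e')$ over $Z$.

In Section~\ref{SL} we express a localization of a W-algebra through the W-algebra of a larger orbit over a larger field. This gives c)$\Rightarrow$a) in Section~\ref{SP}. In Sections~\ref{SI} and~\ref{SC} we compute the following invariant for $D_a(0)$, and in Section~\ref{ST} we deduce b)$\Rightarrow$c).

Let $x_1,\dots,x_n$ be commuting elements of a skew field $D$, with centralizer $C$. We call them \emph{coordinates} if $D$ is generated by $C$ and elements $\partial_1,\dots,\partial_n$ with $[\partial_i,x_j]=\delta_{ij}$. Let $\nu(D)$ be the supremum of all such $n$.

The elements on which all $\ad x_j$ act nilpotently form the ring $\bigoplus_\alpha C\partial^\alpha$, by induction on the order of nilpotence. Filtered by the order in $\partial$, it has associated graded ring $C[\xi_1,\dots,\xi_n]$ with central $\xi_i$. So it is noetherian and $D$ is its quotient field. We also note how to recognize $C$. Suppose that a skew subfield $C_0\subset C$ contains all $[\partial_i,\partial_j]$, is stable under all $\ad\partial_i$, and generates $D$ together with the $\partial_i$. Then $C_0=C$: write an element of $C$ as a fraction over $\bigoplus C_0\partial^\alpha$ and compare coefficients.

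\section{Localizations of W-algebras}\label{SL}

\subsection{W-algebras over arbitrary fields}
Let $E$ be a field. Let $\cA$ be a complete local flat $E[[\hbar]]$-algebra such that $\cA/\hbar\cA$ is a commutative power series algebra. Suppose that a split torus acts on $\cA$ with $\hbar$ homogeneous. The bracket $\hbar^{-1}[\cdot,\cdot]$ induces a skew form on the cotangent space of $\cA/\hbar\cA$. We recall the quantum Darboux lemma, cf.~\cite[2.1]{Lo3}.

\begin{lemma}\label{Ldar}
a) We have $\cA=\mathbb A\hot\cA'$, where $\mathbb A$ is a formal Weyl algebra with homogeneous generators satisfying $[P_i,Q_j]=\hbar\delta_{ij}$, and the form of $\cA'$ is zero. Commuting homogeneous elements of the maximal ideal whose differentials are independent modulo the kernel of the form can be included among the $Q_j$.

b) The \emph{slice algebra} $\cA'$ is unique up to an equivariant isomorphism fixing the centre of $\cA$.
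\end{lemma}
\begin{proof}
a) Modulo $\hbar$ the derivations $\hbar^{-1}\ad Q_j$ are commuting independent vector fields. The formal Poincar\'e lemma therefore solves $[P_1,Q_j]=\hbar\delta_{1j}$ order by order, and we may take $P_1$ homogeneous. Taylor's formula splits off the algebra generated by $P_1,Q_1$, and we continue in its centralizer.

b) Let $\tilde P_i,\tilde Q_i,\tilde\cA'$ be a second decomposition. After a linear change, the differentials of $\tilde P_i,\tilde Q_i$ agree with those of $P_i,Q_i$ modulo the kernel. Then $\cA/(\sum\cA Q_i+\sum\tilde P_i\cA)$ is freely generated by $1$ both as a left $\tilde\cA'$-module and as a right $\cA'$-module. This gives the isomorphism.
\end{proof}

Let $\{e,h,f\}$ be a triple in $\g_E$ and $T\subset G_E$ a split torus centralizing it. Put $\Ue_\hbar:=\mathrm T(\g_E)[\hbar]/(xy-yx-\hbar[x,y])$. Apply the lemma to the completion of $\Ue_\hbar$ at $e$ and to the torus $\kappa(\mathbb G_m)\times T$. The slice algebra has homogeneous generators $\Theta_i$ of positive $\kappa$-weights, and $\hbar$ has weight $2$. The ordered monomials in $\hbar$ and the $\Theta_i$ span a subalgebra $H_\hbar$. We set
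$$\Ue(\g_E,e):=H_\hbar/(\hbar-1).$$
For algebraically closed $E$ this is the usual W-algebra, by the equivariant decomposition theorem \cite{Lo1, Lo2}. By Lemma~\ref{Ldar}, this $E\otimes Z$-algebra commutes with field extensions and depends only on the $G(E)$-orbit of $e$. Restriction of functions identifies $H_\hbar/\hbar H_\hbar$ with $E[S_e]$.

\begin{lemma}\label{Linn}
Let $\Omega\supset E\otimes Z$ be a field and $R:=\Ue(\g_E,e)\otimes_{E\otimes Z}\Omega$. Then $R$ is a noetherian domain, its quotient field has centre $\Omega$, and all $\Omega$-linear derivations of $R$ are inner.
\end{lemma}
\begin{proof}
The algebra $\operatorname{gr}R$ is the algebra of functions on the nilpotent fibre of $S_e$, which is geometrically integral and generically symplectic. So the symbol of a central fraction is a constant. Subtracting this constant leaves a central element of negative degree, which must be zero. The leading term of a derivation of $R$ is a Poisson derivation of $\operatorname{gr}R$. All Poisson derivations of a conical symplectic singularity are Hamiltonian \cite[Section 2]{Lo4}, and induction on the degree finishes the proof.
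\end{proof}

\subsection{Passing to a larger orbit}
Let $\lambda$ be a rational cocharacter of $T$. Denote by $V_j[s]$ the $j$-dimensional simple module over $\{e,h,f\}$ on which $\lambda$ acts by $s$, and put $V_j:=V_j[0]$. We call $\lambda$ \emph{critical} if $|s|\le j+1$ for all summands $V_j[s]$ of $\g_E$, and the number $b$ of summands with $s=j+1$ is positive. Let $\g_i$ be the eigenspaces of $h+\lambda$ and $G_0$ its centralizer.

\begin{proposition}\label{Pstep}
Let $\lambda$ be critical. Then $\Ue(\g_E,e)$ contains the algebra $E[x_1,\dots,x_b]$ of functions on a $T$-module $B\cong\g^f\cap\g_2$, and there is a $T$-equivariant morphism $\iota:B\to\g_2$ with
$$\iota(0)=e,\qquad d_0\iota(B)\oplus[\g_0,e]=\g_2.$$
Put $E':=E(x_1,\dots,x_b)$ and let $e'\in\g_{E'}$ be the image of the generic point of $B$. Then:

a) $e=\lim_{t\to0}\Ad(t^\lambda)e'$ and $k:=d(e')-d(e)-b\ge0$;

b) the localization of $\Ue(\g_E,e)$ at $E[x]\setminus0$ equals $\bigoplus_\alpha C'\partial^\alpha$, where $[\partial_i,x_j]=\delta_{ij}$ and $C'$ is the centralizer of the $x_j$;

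c) $C'\cong\Ue(\g_{E'},e')\otimes W_k$ as $E'\otimes Z$-algebras.
\end{proposition}
\begin{proof}
In this proof degrees refer to the action $t^2\Ad(t^{-h-\lambda})$. Here and in a), we replace $t$ by a power of $t$ to clear denominators. The lowest vector of $V_j[s]$ has weight $j+1-s$ for this action. Hence exactly $b$ of the $\Theta_i$ have degree $0$, and we call them $x_1,\dots,x_b$. The others have positive degree, and $\deg\hbar=2$. Since $\hbar^{-1}[\cdot,\cdot]$ lowers the degree, the $x_i$ commute and every element of $E[x]$ is locally ad-nilpotent. In particular $E[x]\setminus0$ is an Ore set.

Consider the embedding $\Ue_\hbar\to\mathbb A\hot H_\hbar^\wedge$. The $x_i$ have positive $\kappa$-weights. So a homogeneous element of $\g_E$ goes to a series in $\hbar,P_i,Q_i$ and the $\Theta_i$ of positive degree whose coefficients are \emph{polynomials} in $x$. The constant terms of these series define an equivariant morphism $\iota:B\to\g_E$. Its image lies in $\g_2$ because $\deg x_i=0$. It is transversal to $[\g_0,e]$ at $0$ because the directions of $\mathbb A$ span $[\g,e]$. The weights of $\lambda$ on $B$ are positive, which gives the limit in a).

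Series with polynomial coefficients can be re-expanded at the generic point $\eta\in B(E')$. Let $\cA$ be the completion of $H_\hbar\otimes_EE'$ at $\eta$. We obtain a degree-preserving homomorphism from the completion of $\Ue_\hbar\otimes_EE'$ at $e'$ to $\mathbb A\hot\cA$. Its Jacobian is the value at $\eta$ of a polynomial which is nonzero at $0$, so it is an isomorphism. By Lemma~\ref{Ldar}, the slice algebra of $\cA$ is the slice algebra at $e'$.

The generators of this slice algebra have nonnegative degrees, and those of degree $0$ correspond to $\g_2/[\g_0,e']$. This space is zero: the map $G_0\times B\to\g_2$ is dominant, and $G_0$ has an open orbit in $\g_2$ by Vinberg's theorem. Choose a triple $\{e',h',f'\}$ with $h'\in\g_0$. Then $h+\lambda-h'$ centralizes it. As all generators have positive degree, the homogeneous elements of the slice algebra span the algebra $H'_\hbar$ which defines $\Ue(\g_{E'},e')$.

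The elements $x_i-\eta_i$ have degree $0$, so they are independent modulo the kernel of the form. Include them among the Darboux generators of $\cA$, with conjugates $y_i$. The remaining $2k$ Darboux generators have positive degrees. Pass to the span of homogeneous elements and set $\hbar=1$. With $\cO:=E'[[x-\eta]]$ we get
$$\cO\otimes_{E[x]}\Ue(\g_E,e)\cong\cO[y_1,\dots,y_b]\otimes_{E'}\bigl(\Ue(\g_{E'},e')\otimes W_k\bigr).$$
The ring $\cO$ contains the field $E(x)$, and the operators $\ad x_j$ are $\cO$-linear. Taking their common kernel gives
$$\cO\otimes_{E(x)}C'\cong\cO\otimes_{E'}\bigl(\Ue(\g_{E'},e')\otimes W_k\bigr).$$
Reduction modulo the maximal ideal of $\cO$ proves c). The linear equations $[\partial_i,x_j]=\delta_{ij}$ are solvable over $\cO$, hence over $E(x)$. Local nilpotence now gives b).
\end{proof}

We call the passage from $e$ to $e'$ a \emph{step}. For example, suppose that $\{e,h,f\}$ commutes with the $\mathfrak{sl}_2$ of a long root $\beta$. Outside the root spaces of $\pm\beta$, the coroot $\beta^\vee$ has eigenvalues $0,\pm1$. So it is critical with $b=1$, and equivariance gives $e'=e+xe_\beta$ after rescaling $x$. We call this a \emph{long root step}.

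\begin{corollary}\label{Cline}
If $E=\F$, $b=1$ and $e'$ is $G(E')$-conjugate to an element $e_1\in\g$, then $e\sim e_1$.
\end{corollary}
\begin{proof}
Here $C'=\Ue(\g,e_1)\otimes\F(x)\otimes W_k$. Derivations $W_k\to C'$ are inner, so we may change $\partial$ by an element of $C'$ to make it commute with $W_k$. By Lemma~\ref{Linn} we may change it further, in the quotient field, to make it commute with $\Ue(\g,e_1)$. Thus $\Ue(\g,e)\approx\Ue(\g,e_1)\otimes W_{k+1}$ over $Z$.
\end{proof}

\subsection{Chains of steps}
Let $E=\F(z_1,\dots,z_n)$. We say that a skew field $D$ over $K$ is \emph{built on} $(E,e)$ if the following hold: the $z_i$ are coordinates in $D$, their centralizer is the quotient field of $R:=\Ue(\g_E,e)\otimes_{E\otimes Z}K(z)$, and the $\partial_i$ can be chosen with $[\partial_i,R]\subset R$. By Lemma~\ref{Linn}, such a $D$ has centre $K$, and $D\otimes_KK'$ is a skew field for every finite extension $K'/K$. Clearly $D_a(e)$ is built on $(E,e)$ with $n=d(e)+a$.

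\begin{lemma}\label{Lchain}
If $D$ is built on $(E,e)$ and $e'$ is obtained by a step, then $D$ is built on $(E'',e')$, where $E''$ is obtained from $E'$ by adjoining $k$ variables. In particular, if a chain of steps leads from $e\in\g$ to $e'$, then $\nu(D_a(e))\ge d(e')+a$.
\end{lemma}
\begin{proof}
Over a finite Galois extension of $E$, the data $(e,h,f,T)$ are conjugate to data defined over $\F$. There $\partial/\partial z_i$ extends to a derivation of the W-algebra which kills $Z$ and preserves the polynomials in $x$. Averaging over the Galois group gives such a derivation of $\Ue(\g_E,e)$. By Lemma~\ref{Linn} we may assume that it is $\ad\partial_i$.

Let $\partial'_j$ be the conjugates of the $x_j$ from Proposition~\ref{Pstep}. After subtracting $\sum_j[\partial_i,x_j]\partial'_j$, each $\partial_i$ commutes with all $x_j$. Now all $\partial_i$ and $\partial'_j$ normalize $C'$. Change them by elements of $C'$ so that they commute with $W_k$. Then they normalize $\Ue(\g_{E'},e')$. The new coordinates are the $z_i$, the $x_j$ and $k$ commuting generators of $W_k$. Their centralizer is identified by the remark at the end of Section~\ref{SW}.
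\end{proof}

Call $e\in\g_E$ \emph{anisotropic} if no nontrivial split torus centralizes its triple.

\begin{lemma}\label{Lrank}
Some chain of steps leads from $e$ to an anisotropic $e'$ with $d(e')\ge d(e)+\dim T$.
\end{lemma}
\begin{proof}
Let $T\ne1$. The inequalities $|s|\le j+1$ define a rational polytope of cocharacters with $0$ in its interior. Take $\lambda$ in the interior of a facet. Then all weights of $T$ on $B$ are proportional. So a subtorus of corank one fixes $e'$, and hence fixes some triple containing $e'$. Every step increases $d$, and we conclude by induction.
\end{proof}

\section{W-algebras attached to small orbits}\label{SP}

For a set $J$ of roots put $e_J:=\sum_{\gamma\in J}e_\gamma$.

\begin{lemma}\label{Lroot}
Let $J\sqcup\{\beta\}$ consist of simple roots, let $e=e_J$, and let $T$ be the centre of the Levi subgroup of $J$. If $\lambda$ is critical, $b=1$ and $\beta(h+\lambda)=2$, then $e_J\sim e_{J\cup\{\beta\}}$. In particular, this holds if $\beta$ is long and not adjacent to $J$.
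\end{lemma}
\begin{proof}
Let $\mathfrak l$ be the Levi subalgebra of $J\cup\{\beta\}$. The space $\mathfrak l\cap\g_2$ is spanned by the $e_\gamma$ with $\gamma\in J\cup\{\beta\}$, and $e_\beta\notin[\g_0,e]$. So $T$ acts on $B$ by $\beta$. By equivariance $\iota(B)\subset\mathfrak l\cap\g_2$, and $e'=e+xe_\beta$ after rescaling $x$. This element is conjugate to $e_{J\cup\{\beta\}}$ under the $E'$-points of the adjoint maximal torus. Apply Corollary~\ref{Cline}.
\end{proof}

\begin{proposition}\label{Ppos}
If $e\in\overline{\mathbb O}_\g$, then $e\sim0$.
\end{proposition}
\begin{proof}
Let $\g=\mathfrak{sl}_n$ with $e$ not regular, and take $T$ maximal. Its nonzero weights form a root system of type $A$, and the corresponding weight spaces $V_i\otimes V_j$ are multiplicity free. So $b=1$ in the interior of a facet. By the Jordan normal form, Corollary~\ref{Cline} applies. Hence every nilpotent element is equivalent to a regular one.

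In the other types, every orbit in $\overline{\mathbb O}_\g$ contains some $e_J$ with $J$ a set of simple roots. By Lemma~\ref{Lroot} we may delete isolated long roots from $J$. This leaves $J=\varnothing$, or one of the following: $B_1$ in $\mathfrak{so}_{4m+3}$; $A_2$ or $D_3$ in $\mathfrak{so}_{4m+2}$; $A_2$ or $2A_2$ in $E_6$. Five more applications of Lemma~\ref{Lroot} link these to $\varnothing$.

For $\mathfrak{so}_N=\Lambda^2V$ we specify $\lambda$ by the decomposition of $V$:
$$\begin{array}{lll}
N=4m+3,& mA_1\to mA_1+B_1:& V_2^{2m}\oplus V_1\oplus V_1[\pm2];\\
N=4m+2,& mA_1\to(m-1)A_1+A_2:& V_2^{2m-2}\oplus V_2[\pm\frac12]\oplus V_1[\pm\frac52];\\
N=4m+2,& (m-1)A_1+A_2\to(m-1)A_1+D_3:& V_2^{2m-2}\oplus V_3[\pm2].
\end{array}$$
Here $V_j[\pm s]:=V_j[s]\oplus V_j[-s]$. By the Clebsch--Gordan rule, the only summand of $\g$ with $s\ge j+1$ is $V_1[2]$, $V_2[3]$ and $V_3[4]$ respectively.

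The algebra $E_6$ is the sum of three algebras $\mathfrak{sl}(U_i)$ with $\dim U_i=3$, the module $U_1\otimes U_2\otimes U_3$ and its dual. Take $U_1=V_2[1]\oplus V_1[-2]$ and
$$\begin{array}{lll}
2A_1\to A_2+A_1:& U_2=V_2[-\frac12]\oplus V_1[1],& U_3=V_1^3;\\
A_2+2A_1\to2A_2+A_1:& U_2=V_3,& U_3=V_2\oplus V_1.
\end{array}$$
In both cases the only summand with $s\ge j+1$ is $V_2[3]\subset\mathfrak{sl}(U_1)$.
\end{proof}

\section{Coordinates and rational curves}\label{SI}

Let $X$ be an affine variety over a field $L$. Call $x\in X(L)$ \emph{bounded} if no curve $x(\tau)\in X(L(\tau))$ with $x(0)=x$ has a pole at $\tau=\infty$.

\begin{proposition}\label{Pnu}
Let $D$ be built on $(E,e)$ with $n$ coordinates, and let $p$ be a prime. Let $L\supset E$ be a field, $c\in(\g/\!/G)(L)$ a regular semisimple class, and $X:=S_e\cap\pi^{-1}(c)$. Assume that for every finite extension $L'/L$ of degree prime to $p$ the bounded points of $X(L')$ are Zariski dense. Then $\nu(D\otimes_KK')=n$ for every finite extension $K'/K$ of degree prime to $p$.
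\end{proposition}
\begin{proof}
Let $C$ be the centralizer of the $z_i$ in $D\otimes_KK'$, and let $\xi_1,\dots,\xi_n$ be central variables. We first prove the following statement.

$(*)$ If $y\in C(\xi)$ and $C(\xi)$ is generated by elements on which $\ad y$ is nilpotent, then $y\in K'(z,\xi)$.

Send $\hbar$ to $s^2\in L[[s]]$. Send the homogenized generators of $Z$ to power series whose constant terms are the coordinates of $c$, and send the $\xi_i$ to further power series. Choose all these series algebraically independent over $L(s)$. After rescaling by $\kappa(s)$ this embeds $K(z,\xi)$ in $L((s))$. The embedding extends to an embedding of $K'(z,\xi)$ in a finite extension $\Omega$ of $L((s))$ of degree prime to $p$. The residue field $L'$ of $\Omega$ has degree prime to $p$ over $L$.

The base change of $H_\hbar$ to the valuation ring of $\Omega$ is a free lattice in $\Ue(\g_E,e)\otimes_{E\otimes Z}\Omega$, with reduction $L'[X]$. So the quotient field $\Delta\supset C(\xi)$ of this algebra has a discrete valuation $v$ with residue field $L'(X)$ and with the same values as on $\Omega$. The bracket $s^{-2}[\cdot,\cdot]$ induces the symplectic structure of $X$.

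Suppose that $y$ is not central. Choose $y'$ with $[y',y]\ne0$ commuting with $y$. Then $\partial:=[y',y]^{-1}y'$ satisfies $[\partial,y]=1$. So $y$ is a coordinate in $\Delta$, and $\Delta$ is the quotient field of the $\Omega$-algebra on which $\ad y$ is locally nilpotent. Multiply $y$ by an element of $\Omega$ so that $\min_{q\ne0}(v([y,q])-v(q))=0$. Then $\ad y$ induces a nonzero Poisson derivation $\theta$ of $L'(X)$ over $L'$, which is locally nilpotent on a subring with quotient field $L'(X)$. Hence $L'(X)=L'(Y)(\tau)$ for some variety $Y$, with $\theta=d/d\tau$.

The volume form of $X$ is $\theta$-invariant, so it is the product of $d\tau$ and a form on $Y$. Thus it has a pole at $\tau=\infty$. It is regular on $X$, so some function in $L'[X]$ also has a pole there. Therefore no $L'$-point of some dense open subset of $X$ is bounded, a contradiction. So $y$ is central, and Lemma~\ref{Linn} gives $(*)$.

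Now let $x_1,\dots,x_l$ be any coordinates in $D\otimes_KK'$, with conjugates $y_i$, and put $F:=K'(x_1,\dots,x_l)$. The order in $\partial_1,\dots,\partial_n$ defines a discrete valuation on $D\otimes_KK'$ with symbols in $C(\xi)$. Every $\varphi\in F$ is locally ad-nilpotent on a subring with quotient field $D\otimes_KK'$. Passing to symbols and applying $(*)$, we see that the symbols of elements of $F$ generate a subfield $\overline F$ of $K'(z,\xi)$.

We claim that $\overline F$ has transcendence degree $l$ over $K'$. Choose a transcendence basis consisting of symbols, and let $F_1\subset F$ be generated over $K'$ by their lifts. As $\overline F$ is finitely generated, $F/F_1$ has finite residue degree and finite ramification index. So the completion of $F$ is finite over that of $F_1$, and every continuous derivation of $F$ over $F_1$ is zero. But every $K'$-derivation of $F$ has the form $\sum a_i[y_i,\cdot\,]$ with $a_i\in F$, and is therefore continuous. Hence $F$ is algebraic over $F_1$, which proves the claim.

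If two elements have central symbols, the term of their commutator one below the top degree depends only on these symbols. This defines a bracket on $K'(z,\xi)$. It is the standard symplectic one, because $[\partial_i,z_j]=\delta_{ij}$ and $[\partial_i,\partial_j]\in C$. It vanishes on $\overline F$, so $l\le n$.
\end{proof}

\section{Twisted slices}\label{SC}

In this section $\g$ is not of type $A$. We construct a slice to which Proposition~\ref{Pnu} applies.

\subsection{Some subalgebras of maximal rank}
Let $T_0$ be the standard maximal torus of $G$. Choose a prime $p$ and a set of roots $\Pi$ as follows.

(i) In types $B_n$, $C_n$, $D_{2m}$, $E_7$, $E_8$, $F_4$, let $p=2$ and let $\Pi$ be the Kostant cascade. It consists of $\rk\g$ strongly orthogonal roots. All are long, except for one simple root in type $B_{2m+1}$.

(ii) In type $D_{2m+1}$, let $p=2$ and let $\Pi$ consist of the roots $\varepsilon_{2i-1}\pm\varepsilon_{2i}$ with $i<m$ and the last three simple roots.

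(iii) In types $E_6$ and $G_2$, let $p=3$ and let $\Pi$ be the subdiagram $3A_2$, respectively $A_2$, of the extended Dynkin diagram.

Then $\Pi$ is a base of a semisimple subalgebra $\m$ of maximal rank, and all its roots have height $\equiv1\pmod p$. The subgroup $A:=\bigcap_{\beta\in\Pi}\ker\beta$ of $T_0$ is isomorphic to $(\mathbb Z/p)^r$ for some $r$. We have $r=m-1$ in (ii) and $r=1$ in (iii). Put $d_0:=d(e_\Pi)$.
$$\mbox{Table 2}$$
$$\begin{array}{|c|c|c|c|c|c|}\hline
\g&\mathfrak{sp}_{2n}&\mathfrak{so}_{4m}&\mathfrak{so}_{4m+1}&\mathfrak{so}_{4m+2}&\mathfrak{so}_{4m+3}\\\hline
e_\Pi&(2^n)&(3^m,1^m)&(3^m,1^{m+1})&(5,3^{m-1},1^m)&(3^{m+1},1^m)\\\hline\hline
\g&G_2&F_4&E_6&E_7&E_8\\\hline
2d_0&10&30&58&84&156\\\hline\end{array}$$

Fix a primitive $p$-th root of unity $\zeta$. Let $\rho$ be the cocharacter of $T_0$ given by the height, and put $\dot w:=\rho(\zeta)$. Let $y_0$ be a general element of the slice $e_\Pi+\m^f$ with $\Ad(\dot w)y_0=\zeta y_0$. In a factor $\mathfrak{sl}_p$ it is a cyclic element. In the factor $\mathfrak{so}_6$ it has eigenvalues $\pm a,\pm a',0,0$ with general $a,a'$. So $\dot w$ acts on the Cartan subalgebra $\m^{y_0}$ by an element $w$ of the Weyl group, where:

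$\bullet$ $w=-1$ in (i);

$\bullet$ $w$ changes the signs of the first $2m$ coordinates in (ii);

$\bullet$ $w$ has order $3$ and no fixed vectors in (iii).

\noindent No root vanishes on the $\zeta$-eigenspace of $w$, so $y_0$ is regular in $\g$. Let $T_1\supset A$ be its centralizer in $G$.

Choose characters $\chi_1,\dots,\chi_r$ of $T_1$ which are killed by $1+w+\dots+w^{p-1}$ and restrict to a basis of the dual of $A$. The first condition is automatic in (i) and (iii). In (ii) take $\chi_j=\varepsilon_{2j}-\varepsilon_{2m}$ in the coordinates of $T_1$. On $T_1^w$ each $\chi_j$ has order $p$.

\begin{lemma}\label{Lgrp}
Let $A'\subset T_1^w$ be a subgroup on which the $\chi_j$ are independent over $\mathbb Z/p$. If $w$ lies in the Weyl group of $\g^{A'}$, then $d(e)\le d_0$ for all nilpotent $e\in\g^{A'}$.
\end{lemma}
\begin{proof}
As $e_\Pi$ is regular in $\m$, it suffices to conjugate $\g^{A'}$ into $\m$.

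(i) The Weyl group of $\g^{A'}$ contains $-1$, so its cascade consists of $\rk\g$ strongly orthogonal roots. All such sets are conjugate: in an irreducible system such a set contains a long root, which we move to the highest root, and we continue in the orthogonal complement. So $A'$ is conjugate to a subgroup of $A$, and hence to $A$ because $|A'|\ge2^r$. Comparing lengths of roots gives $\g^A=\m$.

(ii) Apply the same argument to the roots of $\g^{A'}$ in $D_{2m}$. After renumbering, the roots $\varepsilon_{2i-1}\pm\varepsilon_{2i}$ with $i\le m$ are trivial on $A'$. They span a sublattice of index $2^r$ in the root lattice of $D_{2m}$, and the latter contains the $\chi_j$. So a root of $D_{2m}$ is trivial on $A'$ only if it lies in this sublattice. Consequently the roots $\pm\varepsilon_j\pm\varepsilon_{2m+1}$ of $\g^{A'}$ involve at most one pair $\{2i-1,2i\}$.

(iii) Take $1\ne s\in A'$. It has order $3$, and $\g^s$ is semisimple because $w$ has no fixed vectors. By the Borel--de Siebenthal classification, $\g^s$ is conjugate to $\m$.
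\end{proof}

\subsection{A cohomology class}
Put $L_0:=\F((u))$, $\varpi:=u^{1/p}$ and $c:=\pi(\varpi y_0)\in(\g/\!/G)(L_0)$. Let $F\supset L_0$ be a field, and let $x\in\g_F$ satisfy $\pi(x)=c$. Write $x=\Ad(g)(\varpi y_0)$ with $g\in G(\bar F)$. For $\sigma\in\operatorname{Gal}(\bar F/F)$ define $i(\sigma)\in\mathbb Z/p$ by $\sigma(\varpi)=\zeta^{i(\sigma)}\varpi$. Then
\begin{equation}\label{Ecoc}\sigma\mapsto g^{-1}\sigma(g)\,\dot w^{i(\sigma)}\end{equation}
is a cocycle in the form of $T_1$ twisted by $w^{-i(\sigma)}$. Its class is the fibre at $x$ of a torsor over $\pi^{-1}(c)$.

A character $\chi$ killed by $1+\dots+w^{p-1}$ maps this twisted torus, by $t\mapsto(\chi(w^jt))_j$, to the norm one torus of $L_0(\varpi)/L_0$. The first cohomology of the latter is $F^\times$ modulo norms from $F(\varpi)$. So we obtain elements $a_\chi(x)\in F^\times$, defined modulo norms and multiplicative in $\chi$. The symbol
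$$\alpha(x):=(u,a_{\chi_1}(x),\dots,a_{\chi_r}(x))\in H^{r+1}(F,\mathbb Z/p)$$
is well defined, and depends only on the $G(F)$-orbit of $x$. If $x$ is integral over a discrete valuation ring containing $L_0$, the $a_\chi(x)$ can be chosen to be units. Then $\alpha(x)$ is unramified and specializes to the class of the reduction of $x$.

Put $L:=L_0((t_1))\cdots((t_r))$. Choose cocharacters $\mu_j$ of $T_0$ such that the $\mu_j(\zeta)$ form the basis of $A$ dual to the $\chi_j$. Let $\tilde G:=G\times\mathbb G_m$ act on $\g$, the second factor by dilations. Set
$$\gamma_*:=\Bigl(\rho(\varpi)^{-1}\prod_j\mu_j(t_j^{1/p}),\ \varpi\Bigr),\qquad e_*:=\gamma_*e_\Pi,\qquad x_*:=\gamma_*y_0,\qquad X:=S_{e_*}\cap\pi^{-1}(c).$$
The elements $\gamma_*^{-1}\sigma(\gamma_*)$ lie in $\tilde G(\F)$ and fix $e_\Pi$ and $y_0$. Hence $e_*=\sum_{\beta\in\Pi}b_\beta e_\beta$ with $b_\beta\in L^\times$, and $x_*\in X(L)$. The character $\chi_j$ sends the cocycle \eqref{Ecoc} of $x_*$ to the Kummer cocycle of $t_j$. Therefore
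\begin{equation}\label{Enz}\alpha(x_*)=\pm(u,t_1,\dots,t_r)\ne0.\end{equation}

\begin{lemma}\label{Lpole}
Let $F$ be a finite extension of $L((t))$. If $x\in X(F)$ has a pole in $t$, then $\alpha(x)=0$.
\end{lemma}
\begin{proof}
Assume that $\alpha(x)\ne0$, so that $\varpi\notin F$. Give $\bar F$ the lexicographic valuation with values in $\mathbb Q^{r+2}$ and residue field $\F$. The group $I:=\operatorname{Gal}(\bar F/F)$ is abelian. It multiplies each monomial in $u,t_j,t$ with rational exponents by roots of unity.

A \emph{normal form} of $x$ consists of a triple $\{e,h,f\}\subset\g$ and an equality $x=\gamma y$, with $\gamma\in\tilde G(\bar F)$ and $y\in S_e(\bar F)$. We require that each $\psi(\sigma):=\gamma^{-1}\sigma(\gamma)$ lies in $\tilde G(\F)$, fixes $e$, and has $G$-component centralizing $h$. Then $\psi$ is a homomorphism with finite image, and $\sigma(y)=\psi(\sigma)^{-1}y$. The element $\gamma_*$ gives a normal form with $e=e_\Pi$.

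Given a normal form, choose a monomial $s$ such that $\kappa(s)y$ is integral with reduction $\bar y\ne e$. Replace $(\gamma,y)$ by $(\gamma\kappa(s)^{-1},\kappa(s)y)$. This is again a normal form, and now $\psi(I)$ fixes $\bar y$. Since $y$ is conjugate to a multiple of $y_0$, the element $\bar y$ is either nilpotent or conjugate to a nonzero multiple of $y_0$.

Suppose that $\bar y$ is nilpotent. Then $d(\bar y)>d(e)$. The semisimple elements of the triples containing $\bar y$ form an affine space, so one of them is fixed by the $G$-components of $\psi(I)$. For this triple the map $G\times S_{\bar y}\to\g$ is smooth and $\psi(I)$-equivariant. It is \'etale at $(1,\bar y)$ on some invariant subvariety. Hensel's lemma lifts $y$ uniquely to this subvariety. So $y=\Ad(g')y'$ with $y'\in S_{\bar y}(\bar F)$ and $\sigma(g')=\psi(\sigma)^{-1}g'\psi(\sigma)$. Thus $x=(\gamma g')y'$ is a normal form for $\bar y$.

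For the initial normal form, $y$ is conjugate to $y_0$ and is not integral. So $s$ has positive valuation and $\bar y$ is nilpotent. Repeating the procedure, we reach a normal form with $d(e)>d_0$ and with $\bar y$ regular semisimple.

Apply Hensel's lemma in the same way to $G\times\g^{\bar y}\to\g$. This moves $y$ into $\g^{\bar y}$ without changing $\psi$ or $\bar y$. Since $\bar y$ is regular, $y$ is then a multiple of $\bar y$. After conjugating $e$, $y$ and $\psi$ by an element of $G(\F)$, we get $x=\Ad(g)(\varpi y_0)$, where $\psi_1(\sigma):=g^{-1}\sigma(g)$ is the $G$-component of $\psi(\sigma)$, and $\psi(I)$ fixes $e$ and $y_0$. As $\Ad(\psi_1(\sigma))y_0=\zeta^{-i(\sigma)}y_0$, the second component of $\psi(\sigma)$ is $\zeta^{i(\sigma)}$. Hence $A':=\psi_1(\ker i)$ lies in $T_1^w$ and fixes $e$.

We check the hypotheses of Lemma~\ref{Lgrp}. Suppose that a nontrivial combination $\chi$ of the $\chi_j$ modulo $p$ is trivial on $A'$. Then the cocycle defining $a_\chi(x)$ has constant values and factors through $i$, so it comes from $L_0$. Every element of $L_0$ is a norm from $L_0(\varpi)$. Thus $a_\chi(x)$ is trivial and $\alpha(x)=0$, contrary to our assumption.

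Next we use a fixed point argument, as in \cite{RY}. Translate an $\F$-point of the flag variety by $g^{-1}$ and take its reduction. The resulting point is fixed by $\psi_1(I)$. So this finite group lies in a Borel subgroup, hence in a torus, and hence in the connected centralizer of $A'$. It contains a representative of $w$, so $w$ lies in the Weyl group of $\g^{A'}$. Lemma~\ref{Lgrp} now gives $d(e)\le d_0$, a contradiction.
\end{proof}

\subsection{The number of coordinates for $\Ue(\g)$}

\begin{proposition}\label{Pval}
We have $\nu(D_a(0)\otimes_KK')=d_0+a$ for every finite extension $K'/K$ of degree prime to $p$.
\end{proposition}
\begin{proof}
First we check that $X$ satisfies the assumption of Proposition~\ref{Pnu}. Let $L'/L$ have degree prime to $p$. By \eqref{Enz}, $\alpha(x_*)\ne0$ over $L'$. By the implicit function theorem, $G(L')x_*\cap X(L')$ is open in $X(L')$ for the $t_r$-adic topology. So the points with $\alpha\ne0$ are Zariski dense.

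These points are bounded. Indeed, let $x(\tau)\in X(L'(\tau))$ have a pole at $\infty$. The class $\alpha(x(\tau))$ is unramified wherever $x(\tau)$ is regular. By Lemma~\ref{Lpole} it vanishes over the completion at every pole. A class unramified on $\mathbb P^1$ is constant by the Faddeev exact sequence \cite[6.9]{GS}. Ours vanishes at the rational point $\infty$, so it is zero, and $\alpha(x(0))=0$.

It remains to build $D_a(0)$ on a pair $(E,e)$ such that $e$ is $G(L)$-conjugate to $e_*$ for some embedding $E\subset L$. Define a set $J\subset\Pi$ of simple roots as follows. It is $B_1$ in type $B_{2m+1}$, $D_3$ in type $D_{2m+1}$, $2A_2+A_1$ in type $E_6$, $A_1$ in type $G_2$, and empty otherwise. By Proposition~\ref{Ppos} we have $D_a(0)\cong D_a(e_J)$, so we may apply Lemma~\ref{Lchain} starting from $e_J$. After conjugating $e_*$ by $T_0(L)$, we have $b_\beta=1$ for $\beta\in J$. Note that $L$ has infinite transcendence degree over $\F$.

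In cases (i) and (ii), long root steps lead from $e_J$ to $e_J+\sum_{\beta\in\Pi\setminus J}x_\beta e_\beta$. Conjugation by $\beta^\vee(L^\times)$ multiplies $b_\beta$ by an arbitrary square. So we may assume the $b_\beta$ with $\beta\notin J$ algebraically independent, and send $x_\beta$ to $b_\beta$.

In case (iii) we have $\Pi=J\sqcup\{\beta\}$. Let $T\supset A$ be the centre of the Levi subgroup of $J$. Choose $\lambda$ so that $h+\lambda$ is the semisimple element of the triple of $e_\Pi$. A three-dimensional module of the $\mathfrak{sl}_3$ containing $e_\beta$ is then $V_2[1]\oplus V_1[-2]$. So this $\mathfrak{sl}_3$ contains $V_2[\pm3]$, and all other summands of $\g$ have $|s|\le2$. Thus $\lambda$ is critical. The space $B^A$ is a line of weight $\beta$, and by equivariance $\iota$ maps it isomorphically onto the line $\{e_J+xe_\beta\}$. Hence $e_*\in\iota(B(L))$. The $G_0(L)$-orbit of $e_*$ is open in $\g_2(L)$. So it also contains the image of a point of $B(L)$ with algebraically independent coordinates, and this point gives the embedding.
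\end{proof}

\section{Proof of Theorem~\ref{T}}\label{ST}

Proposition~\ref{Ppos} gives c)$\Rightarrow$a), and a)$\Rightarrow$b) is clear. Assume b). We may suppose that $\g$ is not of type $A$. Lemma~\ref{Lchain} and Proposition~\ref{Pval} show that
\begin{equation}\label{Ebd}d(e')\le d_0\quad\mbox{whenever a chain of steps leads to $e'$ from some $e_1\sim e$.}\end{equation}

\subsection{Classical types}
Choose a chain from $e$ to an anisotropic $e'\in\g_E$. For $x\in\g_E$ consider the following quadratic form $q_x$. It is $(xv,v)$ for $\mathfrak{sp}_{2n}$ and $(x^2v,v)$ for $\mathfrak{so}_N$, except that for $N=4m+1$ we add an orthogonal summand $\langle1\rangle$. Let $i(x)$ be the Witt index of $q_x$ modulo its radical.

A step from $x$ to $x'$ does not decrease $i$. Indeed, by Proposition~\ref{Pstep}a), a hyperbolic subspace for $q_x$ is hyperbolic over $E'[[t]]$ for the form of $\Ad(t^\lambda)x'$. And the Witt index of $q_{x'}$ is the same over $E'((t))$ as over $E'$. As $e$ is defined over $\F$, we get $\lfloor\frac12\rk q_e\rfloor=i(e)\le i(e')$.

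For $\mathfrak{sp}_{2n}$, anisotropy means that all parts of $e'$ are even and that the forms on the multiplicity spaces are anisotropic. So the partition of $e'$ dominates $(2^n)$, and equals it by \eqref{Ebd}. Then $i(e')=0$ and $\rk e\le1$.

For $\mathfrak{so}_N$, anisotropy means that all parts are odd and that the form $q_j$ on the multiplicity space of each part $j$ is anisotropic. Let $\epsilon\in\{0,1\}$ be the parity of $N$. The sum of the $q_j$ is Witt equivalent to $\epsilon\langle1\rangle$. Since $-1$ is a square, $\dim q_1\le\epsilon+\sum_{j\ge3}\dim q_j$. Hence $e'$ has at most $(N+\epsilon)/2$ parts, and by parity it has no more parts than $e_\Pi$. If $N=4m+2$, then $e'$ has a part $\ge5$, since otherwise $q_1\cong q_3$ and $4$ would divide $N$. Comparing partial sums, we see that the partition of $e'$ dominates that of $e_\Pi$. By \eqref{Ebd} they are equal.

Modulo its radical, $q_{e'}$ is Witt equivalent to $q_1$. By Table~2 its rank is $\dim q_1+2$ for $N=4m+2$, and $\dim q_1$ otherwise. So $i(e')=1$ in the first case and $i(e')=0$ in the others. This gives $\rk e^2\le1,0,3,1$ for $N\equiv0,1,2,3\pmod4$, as required.

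\subsection{Types $F_4$, $E_6$, $E_7$, $E_8$}
By \eqref{Ebd} we have $d(e)\le d_0$. Below are all orbits outside $\overline{\mathbb O}_\g$ of dimension at most $2d_0$. The equivalences come from Lemma~\ref{Lroot}. The brackets show the dimension of the orbit and the rank of the centralizer of its triple.
$$\begin{array}{ll}
F_4:&\tilde A_1\sim A_1+\tilde A_1\ [28,2];\quad A_2\ [30,2];\quad\tilde A_2\ [30,2];\\
E_6:&A_3\sim A_3+A_1\ [56,2];\quad D_4(a_1)\ [58,2];\\
E_7:&A_2\sim A_2+A_1\sim A_2+2A_1\sim A_2+3A_1\ [84,2];\quad A_3\ [84,4];\quad2A_2\ [84,3];\\
E_8:&A_2\sim A_2+A_1\sim A_2+2A_1\sim A_2+3A_1\ [154,3];\quad A_3\ [148,5];\quad2A_2\ [156,4].
\end{array}$$
In every bracket the dimension plus twice the rank exceeds $2d_0$. By Lemma~\ref{Lrank} and \eqref{Ebd}, $e$ lies in none of these orbits.

\subsection{Type $G_2$}
Here $d_0=5$ and $p=3$, and \eqref{Ebd} excludes the regular orbit. The orbits $\tilde A_1$ and $G_2(a_1)$ remain, with $d=4$ and $d=5$. An isomorphism $D_a(e)\cong D_a(0)$ identifies the centres and preserves the degrees of their finite extensions. So Proposition~\ref{Pval} and the next lemma complete the proof of Theorem~\ref{T}.

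\begin{lemma}
If $e$ has type $\tilde A_1$ or $G_2(a_1)$, then $\nu(D_a(e)\otimes_KK')\ge6+a$ for some finite extension $K'/K$ of degree prime to $3$.
\end{lemma}
\begin{proof}
Let $e$ have type $\tilde A_1$ and put $H:=\Ue(\g,e)$. The centralizer of the triple is the $\mathfrak{sl}_2$ of a long root $\beta$, and it embeds in $H$ \cite{Pr2}. Denote its standard basis in $H$ by $\mathsf e,\mathsf h,\mathsf f$, and put $\Delta:=(\mathsf h+1)^2+4\mathsf{fe}$. A \emph{doublet} is a pair $y=(y_1,y_2)$ which transforms under $\ad\mathfrak{sl}_2$ as the standard basis of $\F^2$. For doublets put
$$\langle y,y'\rangle:=y_1y_2'-y_2y_1',\qquad My:=\bigl((\tfrac32-\mathsf h)y_1-2\mathsf ey_2,\ (\tfrac32+\mathsf h)y_2-2\mathsf fy_1\bigr).$$
Then $\langle y,y'\rangle$ is invariant and $My$ is a doublet. Direct computation gives $\Delta y=(M-\frac12)^2y$ and $y\Delta=(M+\frac12)^2y$, whence $\langle My,y'\rangle=-\langle y,My'\rangle$.

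The algebra $H$ is generated by $\mathfrak{sl}_2$, the Casimir element of $\g$ and a doublet $v$, of $\kappa$-weights $2$, $4$ and $5$. Put $\Phi_0:=\langle v,v\rangle$ and
$$\Phi_1:=\langle Mv,v\rangle=\tfrac32\Phi_0-\mathsf h(v_1v_2+v_2v_1)-2\mathsf ev_2^2+2\mathsf fv_1^2.$$
The $\mathfrak{sl}_2$-invariants of $\operatorname{gr}H$ are freely generated by the symbols of the Casimir element, $\Delta$ and $\Phi_1$, of weights $4$, $4$ and $12$. The second generator of $Z$ has weight $12$. It must involve $\Phi_1$, because the nilpotent fibre of $S_e$ is reduced. So $H^{\mathfrak{sl}_2}$ is the polynomial ring $Z[\Delta]$, and we write $\Phi_i=\Phi_i(\Delta)$.

The Leibniz rule gives
$$[\Phi_1,v_1]=\mathsf h(v_1\Phi_0+\Phi_0v_1)+2\mathsf e(v_2\Phi_0+\Phi_0v_2)-\tfrac12\Phi_0v_1-\tfrac52v_1\Phi_0,$$
which is equivalent to
$$\Phi_1v+(M-1)(\Phi_0v)=v\Phi_1-(M+1)(v\Phi_0).$$
This says that $q(M)v=q(-M)v$ for the nonzero polynomial
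$$q(M):=\Phi_1\bigl((M-\tfrac12)^2\bigr)+(M-1)\,\Phi_0\bigl((M-\tfrac12)^2\bigr)\in K[M].$$
The doublets in the quotient field of $H$ form a vector space over $K(\Delta)$, hence over $K(M)$. Therefore $q$ is even.

Let $K'$ be the fixed field of a Sylow $3$-subgroup in the splitting field of $q$. Over $K'$ all irreducible factors of $q$ have odd degree. So none of them except $M$ is preserved by $M\mapsto-M$, even up to sign. Hence $q$ is a scalar multiple of $g(M)g(-M)$ for some $g\in K'[M]$.

Let $D$ be the quotient field of $H\otimes_ZK'$. For $\varphi\in K'(M)$ we have
$$\langle\varphi(M)v,v\rangle=\left.\frac{\varphi(M)q(M)-\varphi(1-M)q(1-M)}{2M-1}\right|_{(M-1/2)^2=\Delta},$$
because both sides are $K'(\Delta)$-linear and agree for $\varphi=1$ and $\varphi=M$. Taking $\varphi=1/q$ shows that $v':=g(M)^{-1}v$ satisfies $\langle v',v'\rangle=0$, that is, $[v_1',v_2']=0$.

The skew field $D$ is generated by $K'$, $\mathfrak{sl}_2$, $v_1'$ and $v_2'$. The elements $\mathsf e$ and $v_1'$ commute and are ad-nilpotent on these generators. Their brackets with $\mathsf h$ are $(2\mathsf e,v_1')$, and their brackets with $v_2'$ are $(-v_1',0)$. These two rows are independent over $\F(\mathsf e,v_1')$, so $\mathsf e,v_1'$ are coordinates in $D$. Together with $4+a$ coordinates from the Weyl algebra, this proves the lemma for $\tilde A_1$.

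Finally, $e_1:=e+e_\beta$ has type $G_2(a_1)$. In the long root step from $e$ we have $k=0$, and the element $x$ is a root vector of $\mathfrak{sl}_2\subset H$, which we may take to be $\mathsf e$. Adjoin a central square root of $x$ to the centralizer of $x$ in $D$, and extend $\ad\partial$ to it. We get a skew field $\tilde D$ generated by $D$ and $\sqrt x$. Over $\F(\sqrt x)$ the element $e+xe_\beta$ is conjugate to $e_1$. So, as in Corollary~\ref{Cline}, $\tilde D$ is the quotient field of $(\Ue(\g,e_1)\otimes W_1)\otimes_ZK'$. Both $\mathsf e$ and $v_1'$ commute with $\sqrt x$, so they remain coordinates in $\tilde D$. Adding $4+a$ further coordinates proves the lemma for $G_2(a_1)$.
\end{proof}

\begin{thebibliography}{CKPR}
\bibitem[BG]{BG} J.~Brundan, S.~Goodwin, \emph{Good grading polytopes}, Proc. London Math. Soc. 94 (2007).
\bibitem[BN]{BN} D.~Butson, S.~Nair, \emph{Inverse Hamiltonian reduction in type A and generalized slices in the affine Grassmannian}, arXiv:2503.19882.
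\bibitem[CM]{CM} D.~Collingwood, W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.
\bibitem[CKPR]{CKPR} J.-L.~Colliot-Th\'el\`ene, B.~Kunyavski\u\i, V.~Popov, Z.~Reichstein, \emph{Is the function field of a reductive Lie algebra purely transcendental over the field of invariants for the adjoint action?}, Compos. Math. 147 (2011).
\bibitem[FMO]{FMO} V.~Futorny, A.~Molev, S.~Ovsienko, \emph{The Gelfand--Kirillov conjecture and Gelfand--Tsetlin modules for finite W-algebras}, Adv. Math. 223 (2010).
\bibitem[Ga]{Ga} B.~Gavrish, \emph{The Gelfand--Kirillov problem for reductive Lie algebras}, arXiv:2612.49999.
\bibitem[GK]{GK} I.~Gelfand, A.~Kirillov, \emph{Sur les corps li\'es aux alg\`ebres enveloppantes des alg\`ebres de Lie}, Publ. Math. IH\'ES 31 (1966).
\bibitem[GS]{GS} P.~Gille, T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.
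\bibitem[GGS]{GGS} R.~Gomez, D.~Gourevitch, S.~Sahi, \emph{Whittaker supports for representations of reductive groups}, arXiv:1610.00284.
\bibitem[Li]{Li} G.~Liu, \emph{Root vector localization and minimal nilpotent finite W-algebras}, arXiv:2611.05855.
\bibitem[Lo1]{Lo1} I.~Losev, \emph{Quantized symplectic actions and W-algebras}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Lo2]{Lo2} I.~Losev, \emph{Finite-dimensional representations of W-algebras}, Duke Math. J. 159 (2011).
\bibitem[Lo3]{Lo3} I.~Losev, \emph{Primitive ideals in W-algebras of type A}, arXiv:1108.4171.
\bibitem[Lo4]{Lo4} I.~Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, Selecta Math. 28 (2022).
\bibitem[Pe]{Pe} A.~Petukhov, \emph{On Gelfand--Kirillov conjecture for some W-algebras}, arXiv:1509.06280.
\bibitem[Pr1]{Pr1} A.~Premet, \emph{Special transverse slices and their enveloping algebras}, Adv. Math. 170 (2002).
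\bibitem[Pr2]{Pr2} A.~Premet, \emph{Enveloping algebras of Slodowy slices and the Joseph ideal}, J. Eur. Math. Soc. 9 (2007).
\bibitem[Pr3]{Pr3} A.~Premet, \emph{Modular Lie algebras and the Gelfand--Kirillov conjecture}, Invent. Math. 181 (2010).
\bibitem[RY]{RY} Z.~Reichstein, B.~Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, Canad. J. Math. 52 (2000).
\bibitem[Sp]{Sp} N.~Spaltenstein, \emph{Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Math. 946, Springer, 1982.
\end{thebibliography}
\end{document}
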